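# Closed hyperbolic surfaces with λ₁ > 1/4 in every large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed hyperbolic surface has, in every sufficiently large degree, a connected cover all of whose new Laplace eigenvalues exceed $1/4$. In particular, in every sufficiently large genus there is an arithmetic Belyi surface with $\lambda_1>1/4$.

## 1. Introduction

Surfaces are connected and orientable. The hyperbolic plane $\mathbb H$ has spectrum $[1/4,\infty)$, and $\limsup\lambda_1\le 1/4$ along any sequence of closed hyperbolic surfaces of growing genus [Hu]. The random Belyi surfaces studied by Brooks–Makover [BM] and Gamburd [Ga] were introduced to understand how large $\lambda_1$ is in large genus.

The best previous results approach $1/4$ from below.

- Hide and Magee [HM] constructed closed surfaces with $\lambda_1\to1/4$. Louder and Magee [LM] gave arithmetic examples.
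- A random degree $N$ cover of a closed surface has new spectrum above $1/4-o(1)$ [MPvH], and in fact above $1/4-O(N^{-c})$ [HMT1].
- Analogous results hold for Weil–Petersson random surfaces [AM, HMT2]. Shen and Wu [SW] obtained $1/4-C/\log N$ in the Brooks–Makover model.

Closed surfaces with $\lambda_1\ge1/4$ were known in only finitely many genera; see [SW, §2]. Whether surfaces of arbitrarily large area with spectral gap at least $1/4$ exist is recorded as open in [SW] and [HP]. For graphs the exact bound can be reached by interlacing polynomials [MSS] or by edge universality [HMY]. For surfaces, the analogue of the double cover theorem of [MSS] is false [HP], and edge universality is not known.

We prove that such surfaces exist. An eigenvalue of a finite cover is *new* if it has an eigenfunction that sums to zero on each fibre.

**Theorem 1.** *Let $X$ be a closed hyperbolic surface. For every sufficiently large $N$ there is a connected cover of $X$ of degree $N$ all of whose new eigenvalues are at least*
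$$\tfrac14+N^{-2/3+10^{-4}}.$$

**Corollary 2.** *In every sufficiently large genus $g$ there is a closed arithmetic Belyi surface with $\lambda_1>\frac14+g^{-2/3}$. There is also an infinite tower of finite covers of closed surfaces, all with $\lambda_1>\frac14$.*

*Proof.* The Bolza surface has genus 2 and $\lambda_1>3.8$ [SU]. It covers the arithmetic $(2,3,8)$ triangle orbifold, so its finite covers are arithmetic Belyi surfaces. Take $N=g-1$ for the first assertion, and iterate Theorem 1 for the second. ∎

We make no claim about uniformly random covers, about congruence covers, or about surfaces with cusps.

The main step concerns free groups. Write $x\lesssim y$ for $x\le N^{o(1)}y$, and put
$$n=N^{1/3},\qquad b=N^{10^{-5}},\qquad \rho_0=b^5/n,\qquad \eta=b^{11}/n^2 .$$
A matrix polynomial $A=\sum_w a_w\otimes w$ over a group defines, on any set on which the group acts, the quadratic form $A(f)=\sum_{a}\sum_w\langle f(a),a_wf(wa)\rangle$. Let $\mu_A$ be its von Neumann spectral measure for the regular action.

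**Theorem 3.** *Fix a finitely generated free group $\mathbb F$. For each $N$ let $A$ be a real self-adjoint matrix polynomial over $\mathbb F$ whose matrix size, number of words, word lengths and coefficient norms are $\lesssim1$. Suppose that $\mu_A$ is supported in $[-1/N,\infty)$, and that $\mu_A((-\infty,s])\lesssim s^{3/2}$ uniformly for $s\ge1/N$. Then for large $N$ there is an action of $\mathbb F$ on $N$ points such that $A(f)\ge\eta|f|^2$ whenever $\sum_af(a)=0$.*

**Method.** We reduce Theorem 3 to the choice of one matching on $N$ points, and choose it one pair at a time. We follow the Green function on the unmatched points, with an infinite tree attached to each. Its first three moments satisfy closed equations up to small errors. Working a distance $\eta$ beyond the spectral edge puts an excess of order $N\eta$ into the first moment. We remove that excess by biasing the choice of pairs during one stage of the process.

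Passing to a free quotient by high Dehn twists is an idea from [LM], and linearization is standard; see [BC]. For adjacency matrices of regular graphs, [OA] pairs half-edges one at a time while tracking resolvents at several parameters, and then uses biased switches to cross the edge. Our process shares that outline. It must handle matrix coefficients of growing size without an explicit tree Green function, and it uses no result of [OA].

## 2. A free cover with the spectral edge of the plane

Let $X=\Gamma\backslash\mathbb H$ have genus $g$, and let $\mathbb F$ be free of rank $g$. In this section $c,C>0$ depend only on $X$.

**Proposition 4.** *For every large $m$ there is a surjection $\varphi_m:\Gamma\to\mathbb F$ with the following properties, where $Y=\ker\varphi_m\backslash\mathbb H$.*

1. *For each $\gamma\in\Gamma$, the word length of $\varphi_m(\gamma)$ is at most $C_\gamma m$.*
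2. *The spectrum of $\Delta_Y$ lies in $[\frac14-e^{-cm},\infty)$.*
3. *For $e^{-cm}\le s\le1$, the spectral projection of $\Delta_Y$ onto $[0,\frac14+s]$ has $\mathbb F$-trace at most $Cs^{3/2}$.*

We use standard facts about the kernel $G_\epsilon(d)$ of $(\Delta_{\mathbb H}-\frac14+\epsilon^2)^{-1}$, uniformly for $0<\epsilon\le2$ [Iw, Ch. 1]. For $d$ bounded away from zero, $G_\epsilon(d)\asymp e^{-(1/2+\epsilon)d}$, and its first two derivatives are $O(e^{-d/2})$. For $\epsilon<\epsilon'$ we have $0\le G_\epsilon-G_{\epsilon'}\le C(\epsilon'-\epsilon)$, including on the diagonal.

*Proof.* **Step 1: long pants.** Fix a pants decomposition, and let $\varphi:\Gamma\to\mathbb F$ be the surjection onto the fundamental group of its dual graph. In each pair of pants draw three disjoint arcs joining the three pairs of boundary components, with endpoints matched across the cuffs. The arcs form a multicurve $\bigcup\zeta_j$ that has no bigons with the cuffs. Let $\psi$ be the product of the right Dehn twists about the $\zeta_j$.

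For a cuff $\alpha$, the measured laminations $\psi^m(\alpha)/m$ converge to $\sum_j i(\alpha,\zeta_j)\zeta_j$ [FLP, Exposé 4], and length is continuous on measured laminations. So in each pair of pants of the twisted decomposition, the three geodesic boundary lengths divided by $m$ converge to $w_1+w_2$, $w_2+w_3$, $w_1+w_3$, with all $w_i>0$. These lengths therefore satisfy, in any order,
$$\ell_1\le Cm,\qquad \ell_2+\ell_3-\ell_1\ge cm .$$
Put $\varphi_m=\varphi\circ\psi_*^{-m}$. Word lengths grow at most linearly under powers of a multitwist, which gives (1). The surface $Y$ consists of copies of the twisted pants, glued along a trivalent tree.

**Step 2: orbit sums.** Let $P$ be one of these pants, with group $\Gamma_P$. Its universal cover is tiled by right-angled hexagons, and the seams of a hexagon are at distance at least $cm$ from each other. A segment of length $d$ therefore crosses at most $1+d/(cm)$ seams. Hence an orbit has at most $Ce^{d/4}$ points within distance $d$ of a given point, and nontrivial elements move points by at least $cm$.

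Distinct lifts of one boundary component are also at distance at least $cm$. Indeed, a segment from one to the other crosses a seam opposite to the first lift in some hexagon. The distance $h$ from that lift to that seam satisfies
$$\cosh^2h\ge \sinh(\ell_2/2)\cosh(\ell_3/2)/\sinh(\ell_1/2),$$
by the pentagon and hexagon formulas [Bu, Ch. 2].

Each hexagon contains a disc $B$ of a fixed radius, since it contains a triangle of area at least $\pi/4$. Consequently there is $\delta=e^{-cm}$ such that
$$\sum_\gamma e^{-d(x,\gamma y)/2}\le\delta\tag{2.1}$$
in the following two cases:

- $x,y\in B$, and $\gamma$ ranges over $\Gamma_P\setminus\{1\}$;
- $x,y$ lie on one lift of a boundary component, and $\gamma\in\Gamma_P$ ranges outside its stabilizer.

**Step 3: one pair of pants.** Put $\epsilon=\delta^{1/3}$ and $\mathcal Q_M(u)=\int_M\big(|\nabla u|^2-(\frac14-\epsilon^2)u^2\big)$. Let $\hat P=\Gamma_P\backslash\mathbb H$, which is $P$ with three funnels attached. For a cuff $\alpha$, let $Z_\alpha$ be the hyperbolic cylinder with core $\alpha$. Both surfaces have spectrum in $[\frac14,\infty)$, because their Poincaré series converge at $1/2$. Their Green functions are the sums of $G_\epsilon$ over their groups.

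For $u\in C_c^\infty(Y)$, let $E_\alpha\ge0$ be the least $\mathcal Q$-energy of an extension of $u|_\alpha$ to a funnel. By symmetry of the cylinder and duality,
$$2E_\alpha=\sup_{f\in C^\infty(\alpha)}\Big(2\int_\alpha fu-\langle f,G_{Z_\alpha}f\rangle\Big).$$
Extending test functions from $\alpha$ by a fixed normal cutoff gives $\|f\|_{H^{-1}(\alpha)}^2\le C\langle f,G_{Z_\alpha}f\rangle$. On $\alpha\times\alpha$, the kernel $G_{\hat P}-G_{Z_\alpha}$ and its derivatives of order at most one in each variable are $O(\delta)$, by (2.1). Thus
$$\langle f,G_{\hat P}f\rangle\le(1+Cm\delta)\langle f,G_{Z_\alpha}f\rangle .$$

The quantity $\mathcal Q_P(u)+E_{\alpha_1}+E_{\alpha_2}+E_{\alpha_3}$ is the energy of an extension of $u|_P$ to $\hat P$. It is therefore at least $2\langle f,u\rangle-\langle f,G_{\hat P}f\rangle$ for every source $f$ on $P$. Optimizing over sources on $\alpha_1$ gives
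$$\mathcal Q_P(u)\ge(1-Cm\delta)E_{\alpha_1}-E_{\alpha_2}-E_{\alpha_3}.\tag{2.2}$$
Taking $f=1_B$ instead, and writing $I(\epsilon)=\iint_{B\times B}G_\epsilon$, gives
$$\mathcal Q_P(u)+E_{\alpha_1}+E_{\alpha_2}+E_{\alpha_3}\ge2\int_Bu-I(\epsilon)-C\delta.\tag{2.3}$$

**Step 4: summing over the tree.** Use (2.3) at a root, and (2.2) at every other pair of pants with $\alpha_1$ facing the root. The sum telescopes:
$$\mathcal Q_Y(u)+Cm\delta\sum_\alpha E_\alpha\ge2\int_Bu-I(\epsilon)-C\delta .$$
The cuffs of $X$ have total length at most $Cm$, so the unit collars in the cylinders $Z_\alpha$ map to $Y$ with total multiplicity at most $Cm$. Cutting off the lift of $u$ in each collar gives $\sum E_\alpha\le Cm\|u\|_{H^1(Y)}^2$. Since $Cm^2\delta\le\epsilon^2$ for large $m$, we obtain
$$(1+\epsilon^2)\int_Y\big(|\nabla u|^2-(\tfrac14-3\epsilon^2)u^2\big)\ge2\int_Bu-I(\epsilon)-C\delta .$$
Scaling $u$ shows that the left side is nonnegative, which proves (2). Optimizing over $u$ gives
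$$\langle1_B,(\Delta_Y-\tfrac14+4\epsilon^2)^{-1}1_B\rangle\le I(2\epsilon)+C\epsilon .$$
Expand the left side as a sum over $\ker\varphi_m$. The identity contributes $I(2\epsilon)$. Since $X$ is compact and $\ker\varphi_m$ is normal, it follows that
$$\sum_{1\ne\gamma\in\ker\varphi_m}G_{2\epsilon}(d(z,\gamma z))\le C\epsilon\qquad(z\in\mathbb H).$$
For $4\epsilon^2\le s\le1$, the positive operator
$$(\Delta_Y-\tfrac14+2s)^{-1}-(\Delta_Y-\tfrac14+4s)^{-1}$$
therefore has diagonal at most $C\sqrt s$. It is at least $2/(15s)$ on the spectral subspace for $[0,\frac14+s]$. This proves (3). ∎

## 3. Two reductions

**Proof of Theorem 1 from Theorem 3.** Fix a smooth, nonnegative, nonzero radial kernel of compact support on $\mathbb H$. On each cover of $X$ it defines the operator $h(\Delta)$, where
$$h(\tfrac14+r^2)=\int \chi(u)\cos(ru)\,du$$
for a smooth, nonnegative, nonzero function $\chi$ of compact support. Thus $h$ is smooth and decreasing on $[0,\frac14]$, and $h(\frac14)-h(\lambda)\ge c\min(1,\lambda-\frac14)$ for $\lambda\ge\frac14$.

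Let $\mathcal D$ be a bounded fundamental domain for $\Gamma$. On the cover associated with a $\Gamma$-set, $h(\Delta)$ is a fixed finite sum $\sum a_\gamma\otimes\gamma$, where the operators $a_\gamma$ on $L^2(\mathcal D)$ have kernels that are smooth on $\mathbb H\times\mathbb H$. Polynomial approximation of smooth functions converges faster than any power of the degree. So there is an orthogonal projection $P$ of rank $N^{o(1)}$ with $\sum\|a_\gamma-Pa_\gamma P\|\le1/N$.

Take $m=O(\log N)$ with $e^{-cm}\le N^{-2}$, and set
$$A=h(\tfrac14)-\sum_\gamma Pa_\gamma P\otimes\varphi_m(\gamma)$$
on the range of $P$. For the regular action, $A$ is an equivariant compression of $h(\frac14)-h(\Delta_Y)$. Proposition 4 and the min–max principle for von Neumann dimension give the hypotheses of Theorem 3.

The resulting action defines a cover of degree $N$ whose new eigenvalues satisfy $h(\frac14)-h(\lambda)\ge\eta-1/N$. Hence $\lambda\ge\frac14+c\eta$, which gives the stated bound. The cover is connected because $0$ is not a new eigenvalue. ∎

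We now reduce Theorem 3 to a matching problem. Let $\mathbb G=\langle\tau,\sigma\mid\tau^N=\sigma^2=1\rangle$. Let $F,q_0,q_1$ be real $D\times D$ matrices, with $F$ and $q_0$ symmetric, $F^2=I$, and $D,\|q_0\|,\|q_1\|\lesssim1$. Call the points of a $\mathbb G$-set *ports*. For a family $x=(x_a)$ of vectors in $\mathbb R^D$ indexed by ports, put
$$q(x)=\sum_a\langle x_a,q_0x_a+2q_1x_{\tau a}\rangle .$$
Call $x$ *matched* if $x_{\sigma a}=Fx_a$ for all $a$. Let $Q$ be the operator of the form $q$ on the matched vectors in $\ell^2(\mathbb G;\mathbb R^D)$, and let $\mu_Q$ be its von Neumann spectral measure.

**Theorem 5.** *Suppose $Q\succeq\rho_0^2$ and $\mu_Q([0,s])\lesssim s^{3/2}$ uniformly for $s>0$. Let $\tau$ act on $\mathbb Z/N$ by translation. For large $N$ there is an involution $\sigma$ of $\mathbb Z/N$ such that $q(x)\ge\eta|x|^2$ for all matched $x$ with $\sum_a x_a=0$.*

**Proof of Theorem 3 from Theorem 5.** Embed $\mathbb F$ in $\mathbb G$ by sending its generators to $\tau^j\sigma\tau^{-j}\sigma$, $j=1,2,\dots$. These belong to a free basis of the kernel of $\mathbb G\to\mathbb Z/N\times\mathbb Z/2$, so $\mu_A$ is unchanged. Replace $A$ by $A+b^{1/2}\rho_0^2$. It now suffices to prove the bound $2\eta$.

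Write each word as $w=s_M\cdots s_1$, with letters in $\{1,\sigma,\tau^{\pm1}\}$ and a common length $M\lesssim1$. Introduce new fields $z_{w,1},\dots,z_{w,M-1}$, and put $z_{w,0}=-a_w^Tf$ and $z_{w,M}=f$. Define
$$q(f,z)=\frac12\sum_{w,a}\Big(M\sum_{l=1}^M|z_{w,l-1}(a)-z_{w,l}(s_la)|^2-|a_w^Tf(a)|^2-|f(a)|^2\Big).$$
For fixed $f$, the minimizer $z^*(f)$ is linear interpolation along each word. We have
$$q(f,z^*(f))=A(f),\qquad q(f,z)\ge A(f)+|z-z^*(f)|^2/M,\qquad |z^*(f)|\lesssim|f| .$$
Put $\phi=(f,z)$ and $x_a=(\phi(a),\phi(\sigma a))$, and let $F$ exchange the two components. Then $q$ has the required shape.

For the regular action, the displayed bounds give $Q\succeq\rho_0^2$. On the spectral subspace $\{Q\le s\}$, with $s$ below a suitable $N^{-o(1)}$, they give $|x|\lesssim|f|$ and $A(f)\lesssim s|f|^2$. So $\mu_Q([0,s])\lesssim s^{3/2}$ by min–max. For larger $s$ this bound is trivial.

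Apply Theorem 5. If $f$ has sum zero, so does $z^*(f)$. Hence $A(f)\ge\eta|x|^2\ge2\eta|f|^2$. ∎

The rest of the paper proves Theorem 5.

**Conventions.** From now on, $O(y)$ denotes a quantity of norm $\lesssim y$. All implied factors are deterministic and uniform. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_p$ for Schatten norms, and $|\cdot|$ for the Euclidean norm of a vector or a $D\times D$ matrix. Since $D\lesssim1$, the usual norms on any fixed tensor power of $\mathbb R^D$ are interchangeable. A $D\times D$ matrix acts on port-indexed vectors at each port separately. For a block matrix $M$ indexed by a set $\mathcal O$ of ports, $\operatorname{tr}_{\mathcal O}M=\sum_aM_{aa}$.

## 4. The tree and the gluing rule

### 4.1 The tree

The $\tau$-orbits in $\mathbb G$ are $N$-cycles, and the pairs $\{a,\sigma a\}$ join them in the pattern of a tree. Put $q_s=q+s|\cdot|^2$ for $0\le s\le2$.

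Cut one pair $\{a,\sigma a\}$. Let $\Lambda_s(v)$ be the minimum of $q_s$ on the half-tree containing $\sigma a$, over $\ell^2$ vectors with $x_{\sigma a}=Fv$ that are matched at all other ports. Since $Q\succeq\rho_0^2$, this is a finite quadratic form, which we identify with its matrix. Clearly $\Lambda_{s'}\succeq\Lambda_s+(s'-s)$ for $s'>s$.

Extend $(Q+s)^{-1}$ by zero on the orthogonal complement of the matched vectors. Let $C_s$ be its diagonal block, and let $\hat g_s$ be its restriction to one cycle. Eliminating half-trees gives
$$C_s^{-1}=\Lambda_s+F\Lambda_sF,\qquad \hat g_s^{-1}=q_s+\Lambda_s .\tag{4.1}$$
In particular, $C_s$ commutes with $F$. The matrix $g_s=C_s^{-1/2}\hat g_sC_s^{-1/2}$ is block circulant, with identity diagonal blocks. Define a positive map on $D\times D$ matrices by
$$\mathcal T(X)=\sum_{c\ne a}(g_s)_{ac}\,FXF\,(g_s)_{ca}.$$

**Lemma 6.** *For $0\le s<s'\le2$,*
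$$\|C_s^{\pm1}\|,\ \|\hat g_s\|\lesssim1,\qquad\|C_s-C_{s'}\|\lesssim(s'-s)(\rho_0^2+s')^{-1/2}.$$
*For $s\le1$ and $0<p\le1$,*
$$\Big\|\sum_{l\ge0}(1-p)^l\mathcal T^l\Big\|\lesssim(p+\rho_0+\sqrt s)^{-1}.$$

*Proof.* The bounds on $C_s$ and $C_s-C_{s'}$ follow by integrating against $\mu_Q$ over dyadic intervals. The bound on $C_s^{-1}$ follows from $\|Q\|\lesssim1$.

Let $\lambda>0$ be the least eigenvalue of $\hat g_s^{-1}$. It is attained by the Fourier symbol at some $\vartheta_0\in2\pi\mathbb Z/N$, on a unit vector $u$. The value of the symbol on $u$ has second derivative $O(1)$, and is minimal on this grid at $\vartheta_0$. On the grid it is therefore at most $\lambda+O(|\vartheta-\vartheta_0|^2)$. Since $C_s$ is the average of the inverse symbol, we get $\|C_s\|\gtrsim\min(\lambda^{-1},\lambda^{-1/2})$. Hence $\|\hat g_s\|\lesssim1$.

For the last bound, use the recursion on one cycle,
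$$\Lambda_s(Fv)=\min_{x_a=v}\Big(q_s(x)+\sum_{c\ne a}\Lambda_s(x_c)\Big).$$
Its minimizer is $x_c^*=(\hat g_s)_{ca}C_s^{-1}v$, and the value at $x$ exceeds the minimum by at least $|x-x^*|^2/\|\hat g_s\|$. Put $\delta=\Lambda_{s'}-\Lambda_s$. Comparing the recursions for $s$ and $s'$ gives
$$\delta(Fv)\ge(s'-s)|v|^2+(1+\|\hat g_s\|\|\delta\|)^{-1}\sum_{c\ne a}\delta(x_c^*).$$
By (4.1), $\|\delta\|\lesssim(s'-s)(\rho_0^2+s')^{-1/2}$. Choose $s'-s=(p/K)^2$, with $1\le K\lesssim1$ so large that $\|\hat g_s\|\|\delta\|\le p$. Then $Z=C_s^{1/2}F\delta FC_s^{1/2}$ satisfies
$$Z\succeq(s'-s)C_s+(1-p)\mathcal T(Z).$$
Iterating this inequality proves the claim. ∎

For $k\le k'\le N$, with $p_k=k/N$, define the positive maps
$$\mathcal T_k=p_k\mathcal T\big(1-(1-p_k)\mathcal T\big)^{-1},\qquad \Phi(k',k)=\frac k{k'}+\Big(1-\frac k{k'}\Big)\mathcal T_k .\tag{4.2}$$
One also has $\Phi(k',k)=\frac k{k'}(1-(1-p_{k'})\mathcal T)(1-(1-p_k)\mathcal T)^{-1}$. Therefore
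$$\Phi(k',k)\Phi(k'',k')=\Phi(k'',k),\qquad\Phi(k',k)\mathcal T_{k'}=\mathcal T_k.\tag{4.3}$$

### 4.2 Gluing

A *state* on a set $\mathcal O$ of $k$ open ports is a block matrix $G=I+S\succeq0$ such that $S(\mathbf 1\otimes v)=\mathbf 1\otimes Fv$ for all $v$. Write $S^\circ$ for the restriction of $S$ to vectors of sum zero. The *energy* of the state is
$$E_G(x)=\sup_y\big(2\langle x,y\rangle-\langle y,Gy\rangle\big)\in[0,\infty].$$

Let $\beta=\{i,j\}$ be a pair of distinct ports with $\|S_{\beta\beta}\|<1$, and put $\mathcal O'=\mathcal O\setminus\beta$. *Gluing* $i$ to $j$ replaces $S$ by
$$S'=S_{\mathcal O'\mathcal O'}+S_{\mathcal O'\beta}\,Y\,S_{\beta\mathcal O'},\qquad Y=(\hat F-S_{\beta\beta})^{-1},\qquad\hat F=\begin{pmatrix}0&F\\F&0\end{pmatrix}.\tag{4.4}$$

**Lemma 7.** *The matrix $G'=I+S'$ is a state, and $E_{G'}(x)=\min_z\big(E_G(x,z,Fz)-|z|^2\big)$.*

*Proof.* Given $y$ on $\mathcal O'$, put $y_\beta=YS_{\beta\mathcal O'}y$ and $u=(I+\hat F)y_\beta$. Then $G(y,y_\beta)=(G'y,u)$. If $y=\mathbf 1\otimes v$, then $y_\beta=(v,v)$, so the condition on constants is preserved.

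Put $w=((z,Fz)-u)/2$, and test $E_G(x,z,Fz)$ with the vector $(y,y_\beta+w)$. The value obtained is
$$2\langle x,y\rangle-\langle y,G'y\rangle+|z|^2+\langle w,(2-G_{\beta\beta})w\rangle,$$
and the last term is nonnegative. Thus $E_G(x,z,Fz)-|z|^2\ge E_{G'}(x)$. Taking $x=0$ and $z=0$ gives $G'\succeq0$.

If $x=G'y$, equality holds at $(z,Fz)=u$. If $x$ is not in the range of $G'$, both sides are infinite. ∎

### 4.3 Three states

Put
$$\rho_1=b^{92}/n,\qquad\rho_2=b^{-223},\qquad s_0=0,\quad s_1=\rho_1^2,\quad s_2=\rho_2^2 .$$
We follow three states $G^{(\nu)}$, $\nu=0,1,2$, gluing the same pairs in each. State 0 will prove the theorem. State 1 controls its eigenvalue distribution, and state 2 controls its large entries. State $\nu$ uses $C_{s_\nu}$, $\Lambda_{s_\nu}$ and the corresponding map $\mathcal T$. By Lemma 6,
$$\|\mathcal T_k\|\lesssim\min\big(1,\,k/(N\rho_\nu)\big).\tag{4.5}$$

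Initially $\mathcal O=\mathbb Z/N$, and each state equals $I+F$ on constant vectors. On vectors of sum zero, states 1 and 2 equal $g_{s_1}$ and $g_{s_2}$. State 0 equals
$$C_0^{-1/2}(\hat g_0^{-1}-\eta)^{-1}C_0^{-1/2}=g_0+O(\eta).$$

Define
$$\mathcal N_\nu(x)=E_{G^{(\nu)}}(C_{s_\nu}^{-1/2}x)-\sum_{a\in\mathcal O}\Lambda_{s_\nu}(x_a).$$
Write $x=x^\circ+\mathbf 1\otimes\bar x$, where $x^\circ$ has sum zero. Initially all three forms are infinite unless $F\bar x=\bar x$. In that case, by (4.1), they equal
$$q(x^\circ)-\eta|x^\circ|^2,\qquad q_{s_1}(x^\circ),\qquad q_{s_2}(x^\circ).$$
By Lemma 7 and (4.1), gluing replaces $\mathcal N_\nu$ by $\min_z\mathcal N_\nu(\cdot,z,Fz)$. At one moment we will also increase $G^{(0)}$, which decreases $\mathcal N_0$. This has two consequences.

**Comparison.** We always have $\mathcal N_0\le\mathcal N_1\le\mathcal N_2$. Add the boundary forms and take convex duals. For $\nu<\nu'$ and $U=C_{s_\nu}^{-1/2}C_{s_{\nu'}}^{1/2}$, this gives
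$$G^{(\nu)}\succeq UG^{(\nu')}U^T,\qquad UU^T=I+O(\rho_{\nu'}),\qquad\|G^{(2)}\|\lesssim\rho_2^{-2}.\tag{4.6}$$
The last bound uses $\Lambda_{s_2}\succeq\Lambda_0+s_2$.

**Finishing.** It suffices to reach a stage at which $G^{(0)}\preceq2$. Complete $\sigma$ by any involution of the remaining ports. For a matched vector on those ports, $\sum\Lambda_0(x_a)=\frac12|C_0^{-1/2}x|^2$, so the final $\mathcal N_0$ is nonnegative. The initial $\mathcal N_0$ is then nonnegative on matched vectors, which is Theorem 5.

## 5. The random process

The number of open ports runs through $k=N,N-2,\dots$. Put
$$k_0=n^2b^{80},\qquad k_1=n^2b^2,\qquad k_2=nb^2,$$
each rounded up to an integer with the parity of $N$. The process ends at $k_2$. Also put
$$L=L_k=n\min(1,k/k_1),\qquad\gamma=\gamma_k=\max(L/\sqrt k,\,b^{-40}),\qquad t=b^{-222},\qquad r=10^6 .$$
Then $\gamma\le1/b$, $L_{k_2}=1+o(1)$, and $N^{1/r}=b^{1/10}$. By (4.5),
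$$\|\mathcal T_k\|\lesssim L_k/n,\qquad\|\Phi(k',k)\|\lesssim L_k/L_{k'}.\tag{5.1}$$

For each state, define
$$T=\operatorname{tr}_{\mathcal O}S,\qquad\mathcal V(X)=\sum_{a,c}S_{ac}FXFS_{ca},\qquad t_m(Z_1,\dots,Z_m)=\operatorname{tr}(SZ_1\cdots SZ_m).$$
Here the $Z_l$ are $D\times D$ matrices. The tensors $t_1,t_2$ carry the same information as $T,\mathcal V$. Also put
$$R_a=\sum_c|S_{ac}|^2,\qquad\varepsilon_a=\max_\nu|S^{(\nu)}_{aa}|,\qquad d_h=\sum_a\varepsilon_a^h .$$

Regard $t_3$ as an element of the third tensor power of matrix space, using the trace pairing. Choose $1\le K_1\lesssim1$ such that each initial $t_3$ satisfies $\|\Phi(N,k)^{\otimes3}t_3\|\le K_1N/2$ for all $k$.

Call a stage *good* if all three states satisfy the following.

- **(G1)** $\|T\|\le\sqrt k$.
- **(G2)** If $k\ge k_1$, then $\|\mathcal V-k\mathcal T_k\|\le b^{1/2}\gamma n^2$ and $\|t_3\|\le K_1N$. If $k<k_1$, then $\|S^\circ\|_2\le L/2$.
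- **(G3)** $d_2\le btL$ and $d_r\le t^r$. In particular, $\varepsilon_a\le t$.

The initial stage is good. There $\varepsilon_a\lesssim\eta$, and $T$ and $\mathcal V-N\mathcal T$ are $O(N\eta)$ for state 0 and $O(1)$ for the other two. A good stage at $k_2$ has $G^{(0)}\preceq2$. So it remains to keep the process good.

**Lemma 8.** *At a good stage, each state satisfies*
$$\|S\|_2^2\lesssim kL/n,\qquad\|S\|_3\lesssim L,\qquad\|\mathcal V/k-\mathcal T_{k-2}\|\lesssim L^2/k,\tag{5.2}$$
$$R_a\lesssim L,\qquad\sum_aR_a^2\lesssim L^3,\qquad R_a\lesssim R:=tL+\rho_2^{-2},\tag{5.3}$$
$$\|S_{ac}\|\lesssim\|G^{(2)}_{ac}\|+\rho_2+\varepsilon_a+\varepsilon_c\qquad(a\ne c).\tag{5.4}$$

*Proof.* The bounds (5.2) follow from (G2) and (4.5). For the middle one when $k\ge k_1$, use $S\succeq-1$ to get $\|S\|_3^3\le\operatorname{tr}S^3+2kD$.

Let $M=(S^2)^{1/2}$. Since $M\preceq S+2$, we have $M_{aa}=O(1)$. The inequalities $S^2\preceq\|S\|M$ and $R_a^2\le\operatorname{tr}M_{aa}\operatorname{tr}(M^3)_{aa}$ give the first two bounds in (5.3).

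By (4.6), $G=UG^{(2)}U^T+P$, with $P\succeq0$, $\|P\|\lesssim L$ and $\|P_{aa}\|\lesssim\rho_2+\varepsilon_a$. For state 2, take $U=I$ and $P=0$. This gives (5.4). The squared row norms of $G^{(2)}$ and $P$ are $\lesssim\rho_2^{-2}$ and $\lesssim tL$ respectively, which gives the last bound in (5.3). ∎

We record the numerical consequences
$$R\lesssim tn,\qquad R\lesssim t\sqrt k/b,\qquad d_2\le t\sqrt k,\qquad\sum_aR_a^2\lesssim k\min(R,tL).\tag{5.5}$$

**Allowed pairs.** Forbid $(i,j)$ if some port $a$ has both $\|G^{(2)}_{ai}\|\ge\rho_2$ and $\|G^{(2)}_{aj}\|\ge\rho_2$. This includes $i=j$. By the row bound for $G^{(2)}$, each port lies in $O(\rho_2^{-8})$ forbidden pairs, and $\rho_2^{-8}<N^{0.02}$. For an allowed pair, (5.4) gives $\|S_{\beta\beta}\|\lesssim t$ in each state, so gluing is defined.

**The bias.** The *window* is the range $k_0<k\le2k_0$. Outside it, put $\theta=0$. Inside it, let $\Pi$ be the spectral projection of $S^{(0)}$ onto $[y_*,\infty)$, where $y_*=nb^{-104}$, and put
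$$\Theta_{ij}=\operatorname{tr}(F\Pi_{ij}),\qquad\theta=-nb^{12}\Theta .$$
The matrix $\Theta$ is symmetric, $\Theta\mathbf 1=0$, and $\|\Theta\|\le D$. Since $\Pi\preceq S^2/y_*^2$, we have $|\theta_{ij}|\lesssim nb^{12}R/y_*^2\lesssim b^{-2}$.

**A step.** Choose an allowed ordered pair with probability proportional to $1+\theta_{ij}$, and glue it. Then
$$\mathbb P(i,j)=\frac{1+\theta_{ij}+\xi_{ij}}{k^2}\le\frac{1+O(1/b)}{k^2},\qquad\|\theta+\xi\|\lesssim\sqrt k/b,\tag{5.6}$$
where $\xi$ is symmetric with absolute row sums $\lesssim N^{0.02}$. Each marginal probability is $k^{-1}+O(N^{0.02}k^{-2})$.

**The reset.** On arrival at $k_0$, write $T=T_+-T_-$ for the positive and negative parts of $T$ in state 0. Add the positive semidefinite matrix
$$(I-\mathbf 1\mathbf 1^T/k)\otimes T_-/(k-1)$$
to that state. This replaces $T$ by $T_+$.

We stop the process as soon as a stage is not good, checking both before and after the reset.

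## 6. One step

In this section expectations are conditional on a good stage. A prime denotes the value after one gluing, and $\Delta$ denotes the increment.

**Lemma 9.** *For each state,*
$$\mathbb E\Delta T=\tfrac2k(\mathcal V/k-1)T+\tfrac2{k^2}\operatorname{tr}_{\mathcal O}\big(S(\theta\otimes F)S\big)+O(L/k),\tag{6.1}$$
$$\mathbb E\Delta\mathcal V=-\tfrac4k(\mathcal V-1)+\tfrac2{k^2}\mathcal V^2+O(\gamma L^2/k),\tag{6.2}$$
$$\mathbb E\Delta t_3=\tfrac2k\sum_{l=1}^3(\mathcal V/k-1)_l\,t_3+O\big((\gamma L^3+1)/k\big),\tag{6.3}$$
*where the subscript $l$ indicates the tensor factor acted on. Moreover, for $m=1,2,3$,*
$$\mathbb E\|\Delta t_m\|^2\lesssim L^{2m}(\gamma^2+1/L)/k.\tag{6.4}$$

*Proof.* Fix $Z_1,\dots,Z_m$ of norm at most one, and let $P$ be the coordinate projection onto $\beta$. By (4.4),
$$t_m'=\operatorname{tr}\prod_{l=1}^m(S+SPYPS)(Z_l-PZ_l).$$
Expand the product. Consider a term with $u$ *insertions* $SPYPS$ and $v$ *deletions* $-PZ_l$, where $u+v\ge1$. It is the trace of a cyclic product of $u+v$ blocks $B_l=(W_l)_{\beta\beta}$, separated by $Y$'s and $Z$'s. Here $W_l=SZS\cdots ZS$ has $l\le4$ factors $S$. Divide each $B_l$ by $L^{l-1}$. The total factor extracted from the term is $L^{m-v}$.

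Let $\alpha_a$ be the maximum of $\|(W_l)_{aa}\|/L^{l-1}$ over the words that occur. Let $\omega$ be the corresponding maximum for the $(i,j)$ and $(j,i)$ blocks with $l\ge2$, and let $\omega_1=\|S_{ij}\|$. For $l\ge2$ we have $\|(W_l)_{ac}\|\lesssim L^{l-2}\sqrt{R_aR_c}$ and $\|W_l\|_2\lesssim L^l$. So Lemma 8 and (G3) give
$$\alpha_a,\omega\lesssim1,\qquad\omega_1\lesssim t,\qquad\sum_a\alpha_a^2\lesssim L,$$
$$\mathbb E\omega^2\lesssim\gamma^2/k,\qquad\mathbb E\omega_1^2\lesssim1/k,\qquad\mathbb E\|B_1\|^2\lesssim\gamma^2L/k .$$
Every normalized block has mean square $\lesssim L/k$. Call an expectation *negligible* if it is $O(\gamma L^m/k)$.

*Terms with a deletion.* A single deletion has mean $-2t_m/k$, up to a negligible error from the marginals. A term with at least two blocks, one of them $B_1$, is negligible by Cauchy–Schwarz.

The only other term occurs for $m=3$ and has the shape $\operatorname{tr}(YB_2ZB_2')$. Here $Y=\hat F+O(\|B_1\|)$, and each summand of $\operatorname{tr}(\hat FB_2ZB_2')$ contains an off-diagonal block. So this term is negligible too.

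All terms with a deletion have mean square $\lesssim L^{2m-1}/k$.

*Terms with no deletion.* Expand $Y=\sum_{l\ge0}(\hat FB_1)^l\hat F$. Each resulting term is a trace of a product of factors $\hat FB$, of which one, two or three have $l\ge2$.

Conjugate by $\operatorname{diag}(\sqrt{\alpha_i},\sqrt{\alpha_j})$, taking a limit if an $\alpha$ vanishes. Every normalized factor then has norm
$$\lesssim\chi:=\omega+\omega_1+\sqrt{\alpha_i\alpha_j},$$
and $\hat FB_1$ also has norm $\lesssim\sqrt t$. The moment bounds above give $\mathbb E\chi^4\lesssim\gamma^2/k$.

The terms with at least four factors sum to $O(L^m\chi^4)$. By parity, each summand of a three-factor trace contains an off-diagonal block, so those terms are $O(L^m(\omega+\omega_1)\chi^2)$. Both kinds are negligible.

In a two-factor term $\operatorname{tr}(\hat FB\hat FB')$, the off-diagonal blocks contribute $O(L^m\omega(\omega+\omega_1))$, which is negligible. By (5.6), the diagonal blocks contribute
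$$\tfrac2{k^2}\operatorname{tr}\big(F\operatorname{tr}_{\mathcal O}(W)\,F\operatorname{tr}_{\mathcal O}(W')\big)+O\big(L^{m+1}\|\theta+\xi\|/k^2\big)$$
to the mean, and the error is negligible. For $m=1$ this is the $\mathcal V$ term in (6.1). For $m\ge2$ and $W'=S$ it is negligible, by (G1) and $\|W_{m+1}\|_1\lesssim L^{m+1}$. The cases with two insertions give the $\mathcal V^2$ term in (6.2) and the three $\mathcal V$ terms in (6.3).

Finally, each of the $m$ one-factor terms has mean
$$\tfrac2{k^2}\operatorname{tr}\big(W_{m+1}\,((\mathbf 1\mathbf 1^T+\theta+\xi)\otimes F)\big).$$
By the condition on constants, $\mathbf 1\mathbf 1^T$ contributes $\frac2k\operatorname{tr}(FZ_1\cdots FZ_m)$. This gives the term $4/k$ in (6.2), and is $O(1/k)$ in the other two equations. For $m\ge2$, the contribution of $\theta+\xi$ is negligible by the trace-norm bound. For $m=1$, the contribution of $\xi$ is negligible because $\|W_2\|_1\lesssim kL/n$, and that of $\theta$ is displayed in (6.1).

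The terms with no deletion sum to $O(L^m(\omega+\chi^2))$, which completes the proof of (6.4). ∎

To control the diagonal blocks, put
$$\psi_h(X)=|X|^{h-2}X^2,\qquad H_h=\sum_a\psi_h(S_{aa})\qquad(h=2,r).$$
Then $d_h\le\sum_\nu\operatorname{tr}H_h^{(\nu)}$. Write $\Phi_k=\Phi(k,k-2)$.

**Lemma 10.** *For each state,*
$$\mathbb EH_2'\preceq\Phi_kH_2+O(b^{1/2}tL/k),\qquad\mathbb EH_r'\preceq\Phi_kH_r+O(b^{-3/10}t^r/k).$$

*Proof.* Fix $a$. Put $u_c=S_{ac}$ for $c\ne a$, and $u_a=0$. Positivity of $G$ gives $\|u_c\|\le1+t$. Let $\delta_a=(u_i,u_j)Y(u_i,u_j)^T$ if $a\notin\beta$, and $\delta_a=0$ otherwise. Then
$$H_h'=\sum_a\psi_h(S_{aa}+\delta_a)-\psi_h(S_{ii})-\psi_h(S_{jj}).$$
The Neumann series gives
$$Y_{ij}=F+O(\omega_1+\varepsilon_i\varepsilon_j),\qquad Y_{ii}=FS_{jj}F+O(\varepsilon_j\omega_1+\varepsilon_j^2).\tag{6.5}$$

*The mean of $\delta_a$.* Since $\sum_cu_c=F-S_{aa}$, equation (5.6) and (G1) give
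$$\mathbb E\,u_iFu_j^T=O(k^{-2}+R_ak^{-3/2}),\qquad\mathbb E\,u_iFS_{jj}Fu_i^T=O\big((R_a+\sqrt{R_ad_2}/b)k^{-3/2}\big).$$
The remainders in (6.5), and the event $a\in\beta$, contribute $O(R_ak^{-3/2})$ by Cauchy–Schwarz. Hence
$$k\|\mathbb E\delta_a\|\lesssim(R_a+\sqrt{R_ad_2}/b)/\sqrt k+1/k.\tag{6.6}$$

*The expansion.* Put $y=\|u_i\|^2\varepsilon_j+\|u_j\|^2\varepsilon_i$ and $z=\|u_i\|\|u_j\|$. The function $\psi_h$ is a homogeneous polynomial of degree $h$. So for $a\notin\beta$,
$$\psi_h(S_{aa}+\delta_a)=\psi_h(S_{aa})+\mathrm d\psi_h(S_{aa})[\delta_a]+\psi_h(u_iY_{ii}u_i^T)+\psi_h(u_jY_{jj}u_j^T)+\mathrm{Err}.$$
For $h=2$ the error is $O(yz+z^2)$. For $h=r$ it is
$$O\big(\varepsilon_a^{r-2}(y^2+z^2)+\varepsilon_ay^{r-1}+y^{r-1}z+z^r\big).$$

*The main terms.* For symmetric $X$ we have $\psi_h(uXu^T)\preceq\|u\|^{2h-2}u\psi_h(X)u^T$. By (6.5) and (5.6), the two terms containing $Y$, summed over $a$, have mean at most $2k^{-2}\mathcal V(H_h)+O(d_h/(bk))$. Removing $i$ and $j$ contributes $-2H_h/k+O(d_h/(bk))$. By (5.2), these terms and $H_h$ add up to at most $\Phi_kH_h+O(d_h/(bk))$.

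*The remaining terms for $h=2$.* By (5.5) and (6.6),
$$k\sum_a\varepsilon_a\|\mathbb E\delta_a\|\lesssim\sqrt{d_2\,tL}+d_2/b+\sqrt{d_2/k}\lesssim b^{1/2}tL .$$
Also $k\sum_a\mathbb Ez^2\lesssim tL$ and $k\sum_a\mathbb Ey^2\lesssim d_2\le btL$. Cauchy–Schwarz completes this case.

*The remaining terms for $h=r$.* Since the pair is allowed, (5.4) gives $z\lesssim\rho_2+\varepsilon_a+\varepsilon_i+\varepsilon_j$. Using $\sum_aR_a^2\lesssim kR$, we obtain
$$\begin{aligned}
k\textstyle\sum_a\varepsilon_a^{r-1}\|\mathbb E\delta_a\|&\lesssim d_{r-1}\,t/b,\\
k\textstyle\sum_a\varepsilon_a^{r-2}\,\mathbb E(y^2+z^2)&\lesssim d_{r-2}(Rd_2+R^2)/k,\\
k\textstyle\sum_a\varepsilon_a\,\mathbb Ey^{r-1}&\lesssim d_{r-1}\sqrt{Rd_2/k},\\
k\textstyle\sum_a\mathbb Ey^{r-1}z&\lesssim k^{-1}\textstyle\sum_j\varepsilon_j^{r-1}\sum_aR_a\|S_{aj}\|\lesssim d_{r-1}R/\sqrt k,\\
k\textstyle\sum_a\mathbb Ez^r&\lesssim(d_{r-2}+k\rho_2^{r-2})R^2/k .
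\end{aligned}$$
Hölder's inequality gives $d_{r-l}\le b^{l/10}t^{r-l}$ for $l=1,2$. Also $k\rho_2^{r-2}\le t^{r-2}$. By (5.5), every line is $\lesssim b^{-3/10}t^r$. ∎

## 7. The bias has the right sign

The matrix $F$ is indefinite, so the sign of the bias term in (6.1) is not evident. The following lemma supplies it.

**Lemma 11.** *There is $K_2\lesssim1$ with the following property. If $k$ is in the window and all stages so far are good, then $S=S^{(0)}$ satisfies*
$$\operatorname{tr}_{\mathcal O}\big(S(\Theta\otimes F)S\big)\succeq\frac k{K_2}\mathcal T_k(I)-O(kb^{-12}).$$

*Proof.* Put $\kappa=b^{-119}$. At every good stage with $k_0\le k\le k_0b^{120}$, condition (G2) gives $\mathcal V/k=\mathcal T_k+O(\kappa)$ for all three states.

**Step 1: small eigenvalues carry little mass.** Let $\phi_y(s)=s^2$ for $|s|\le y$, and $\phi_y(s)=2y|s|-y^2$ otherwise. Then
$$\operatorname{tr}\phi_y(S)=\max_{Z=Z^T,\ \|Z\|\le y}\big(2\operatorname{tr}ZS-\|Z\|_2^2\big).$$
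For $\nu=1,2$, (4.6) gives $S=\tilde S+P$, with $\tilde S=US^{(\nu)}U^T+(UU^T-I)$ and $P\succeq0$. By (G1), $\operatorname{tr}P\lesssim k\rho_\nu+\sqrt k$. Hence
$$\operatorname{tr}\phi_y(S)\le\|\tilde S\|_2^2+2y\operatorname{tr}P\lesssim\|S^{(\nu)}\|_2^2+k\rho_\nu^2+y(k\rho_\nu+\sqrt k).$$
By (4.5), $\|S^{(\nu)}\|_2^2\lesssim k(\kappa+k/(N\rho_\nu))$. Taking $\nu=2$, and then $\nu=1$, gives
$$\operatorname{tr}\phi_1(S)\lesssim k\kappa\quad(k_0\le k\le k_0b^{120}),\qquad\operatorname{tr}\phi_{y_*}(S)\lesssim kb^{-12}\quad(k_0\le k\le2k_0).\tag{7.1}$$

**Step 2: approximate positivity on the tree.** Write $\mathcal F(X)=FXF$ and $\mathcal W_k=\mathcal T_k\mathcal F$. The map $\mathcal T\mathcal F$ is self-adjoint for the Hilbert–Schmidt product, because $g_0$ is symmetric and circulant. Hence $\mathcal W_k$ is self-adjoint.

Write $S=S_+-S_-$. We have $\|S_-\|\le1$. By (7.1), $\|S_-\|_2^2\lesssim k\kappa$, and $S_+$ is the sum of a matrix of trace norm $\lesssim k\kappa$ and a matrix of squared Hilbert–Schmidt norm $\lesssim k\kappa$. Since $\operatorname{tr}(SXSX^T)=\langle X,\mathcal V\mathcal FX\rangle$, it follows that
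$$0\le\operatorname{tr}(S_+XS_+X^T)=k\langle X,\mathcal W_kX\rangle+O(k\kappa|X|^2).\tag{7.2}$$

Now let $k$ be in the window, and choose an earlier stage $k'\asymp k_0/\kappa$. By (7.2) at that stage, $-O(\kappa)\preceq\mathcal W_{k'}\preceq K$ for some $1\le K\lesssim1$. For any matrix $C$, put $C^\sharp=(1-\mathcal T_{k'})C$, so that $C=\mathcal W_{k'}\mathcal FC+C^\sharp$. Then
$$\langle\mathcal FC,C\rangle\ge\frac{|C-C^\sharp|^2}K-O(\kappa)|C|^2-|C||C^\sharp|\ge\frac{|C|^2}{2K}-O(|C^\sharp|^2).\tag{7.3}$$
By (4.2) and (4.3), we also have
$$(1-\mathcal T_{k'})\mathcal W_k=O(k/k')=O(\kappa).\tag{7.4}$$

**Step 3: the bias term.** Fix a unit vector $v\in\mathbb R^D$. For each port $a$, and each $w$ in an orthonormal basis of the range of $\Pi$, put
$$x^a=S(e_a\otimes v),\qquad C_{a,w}=\sum_ix^a_i\,w_i^T .$$
Direct expansion gives
$$v^T\operatorname{tr}_{\mathcal O}\big(S(\Theta\otimes F)S\big)v=\sum_{a,w}\langle\mathcal FC_{a,w},C_{a,w}\rangle.\tag{7.5}$$
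For any matrix $X$, the bounds $\|S\|\lesssim n$ and $\Pi\preceq S_+/y_*$ give
$$\sum_{a,w}\langle X,C_{a,w}\rangle^2\le\operatorname{tr}(S^2X\Pi X^T)\lesssim b^{104}\operatorname{tr}(S_+XS_+X^T)+k\kappa|X|^2 .$$
Apply this to the images under $(1-\mathcal T_{k'})^*$ of an orthonormal basis of matrix space. By (7.2) and (7.4),
$$\sum_{a,w}|C_{a,w}^\sharp|^2\lesssim b^{104}k\kappa=kb^{-15}.$$

On the other hand, $\operatorname{tr}C_{a,w}=\langle x^a,w\rangle$. Therefore
$$D\sum_{a,w}|C_{a,w}|^2\ge v^T\operatorname{tr}_{\mathcal O}(S\Pi S)v\ge v^T\mathcal V(I)v-\operatorname{tr}\phi_{y_*}(S)\ge k\,v^T\mathcal T_k(I)v-O(kb^{-12}).$$
Substituting (7.3) into (7.5) proves the lemma with $K_2=2KD$. ∎

## 8. Proof of Theorem 5

We show that with probability $1-o(1)$, the conditions (G1)–(G3) hold at every stage up to and including the stopping time. The process then reaches $k_2$ at a good stage, which suffices by §4.3. All martingales below are stopped with the process.

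**The effect of the reset.** By (G1), the matrix added at the reset has norm $O(k^{-1/2})$. It changes $\mathcal V$ by $O(1)$ and $t_3$ by $O(\sqrt k)$. It changes $H_2$ by $O(\sqrt{d_2}+1)=O(tn)$, and $H_r$ by $O(d_{r-1}k^{-1/2}+k^{1-r/2})=O(t^r/b)$. These changes are absorbed by the accumulated errors below.

**The moment equations.** Put
$$\mathcal E=\mathcal V-k\mathcal T_k,\qquad J_k=2k^{-2}\operatorname{tr}_{\mathcal O}\big(S(\theta\otimes F)S\big).$$
From (4.3), $(k-2)\mathcal T_{k-2}=(k-4)\mathcal T_k+2\mathcal T_k^2+O(1/k)$. Lemma 9, (5.2), (G1) and (G2) therefore give
$$\begin{aligned}
\mathbb ET'&=\Phi_kT+J_k+O(L/k),\\
\mathbb E\mathcal E'&=\Phi_k\mathcal E\Phi_k+O(\gamma n^2/k)&&(k>k_1),\\
\mathbb Et_3'&=\Phi_k^{\otimes3}t_3+O(\gamma N/k)&&(k>k_1).
\end{aligned}\tag{8.1}$$

Give these three equations the weights $w_k=L_k$, $\gamma_kn^2$ and $\gamma_kN$. By (6.4), their martingale increments divided by $w_k$ have conditional mean square $\lesssim1/k$. By Doob's inequality, with probability $1-o(1)$ all partial sums of these normalized increments have norm at most $b^{1/4}$.

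On that event, solve (8.1) using (4.3). For fixed $k$, the product of $w_{k'}$ with the propagator from $k'$ to $k$ has supremum and total variation in $k'$ that are $\lesssim w_k$. This follows from the explicit formula (4.2), the bounds (5.1), and the monotonicity of the scalar factors. Summation by parts shows that the martingale increments and the error terms together contribute $O(b^{1/4}w_k)$ at stage $k$.

**Condition (G2) for $k\ge k_1$.** We obtain
$$\|\mathcal E\|\lesssim b^{1/4}\gamma n^2,\qquad\|t_3\|\le K_1N/2+O(b^{-3/4}N).$$
These imply (G2) for large $N$.

**Condition (G1).** In the window, $J_k=O(nb^{12}/k)$. For states 1 and 2, (4.5) gives $\|\Phi(k',k)\|\lesssim\min(1,k/k_0)$ when $k'$ is in the window. Hence, for these states,
$$\|T\|\lesssim b^{1/4}L+nb^{12}\min(1,k/k_0)\lesssim b^{-3/4}\sqrt k .$$

For state 0 before the reset, $\|T\|\lesssim nb^{12}\le b^{-28}\sqrt k$. We also need a one-sided bound on arrival at $k_0$. The initial value of $T$ is $O(N\eta)=O(nb^{11})$, and
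$$\Phi(N,k_0)(I)\preceq\mathcal T_{k_0}(I)+(k_0/N)I .$$
In the window, Lemma 11 gives
$$J_k\preceq-\frac{2nb^{12}}{K_2k}\mathcal T_k(I)+O(n/k).$$
The propagators are positive maps, and $\Phi(k-2,k_0)\mathcal T_k=\mathcal T_{k_0}+O(1/k)$. The sum of $2/k$ over the steps of the window is at least $1/3$. Thus, on arrival at $k_0$,
$$T\preceq\Big(N^{o(1)}nb^{11}-\frac{nb^{12}}{3K_2}\Big)\mathcal T_{k_0}(I)+O(b^{1/4}n).$$
The coefficient in parentheses is negative for large $N$. So after the reset, $T=O(b^{1/4}n)$. Restarting (8.1) at $k_0$ gives $\|T\|\lesssim b^{1/4}L\le b^{-3/4}\sqrt k$ at all later stages.

For the remaining conditions we use the following form of the maximal inequality. Let a nonnegative process have initial value at most $v_0$, and suppose its conditional mean increments are bounded above by nonnegative constants with sum $v_1$. Then it ever exceeds $\lambda$ with probability at most $(v_0+v_1)/\lambda$.

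**Condition (G2) for $k<k_1$.** Put $u=\|S^\circ\|_2^2=\operatorname{tr}\big((\mathcal V-1)(I)\big)$. At a good stage $k_1$, (4.5) and (G2) give $u\lesssim b^{-1/2}n^2$. For $k\le k_1$, equation (6.2) gives
$$\mathbb Eu'\le(1-4/k)u+O(L^2/(bk)).$$
Since $1-4/k\le(L_{k-2}/L_k)^2$, the conditional mean increments of $u/L^2$ are at most $O(1/(bk))$. So $u/L^2$ ever exceeds $1/4$ with probability $\lesssim b^{-1/2}$.

**Condition (G3).** Fix a stage $k'$. For $k\ge k'$, consider the nonnegative process
$$W_h(k)=\operatorname{tr}\big(\Phi(k,k')H_h\big).$$
By Lemma 10, (4.3) and (5.1), its initial value plus the total bound on its mean increments is $\lesssim b^{1/2}tL_{k'}$ for $h=2$, and $\lesssim b^{-3/10}t^r$ for $h=r$. With probability $1-O(b^{-1/5})$, therefore,
$$\sup_kW_2(k)\le b^{3/4}tL_{k'},\qquad\sup_kW_r(k)\le b^{-1/10}t^r .$$
For $k'\le k\le2k'$, formula (4.2) gives $\operatorname{tr}H_h\le2W_h(k)$. A union bound over the three states and $O(\log N)$ choices of $k'$ proves (G3) at every stage.

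Thus, with probability $1-o(1)$, no condition fails. This proves Theorem 5, and with it Theorems 3 and 1. ∎
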